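\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hp}{\mathbb H}
\newcommand{\dd}{\mathbf d}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\modu}{mod}

\title[Complex bounds for arbitrary rotation number]{Complex a priori bounds for critical circle and quasicircle maps with arbitrary rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove complex a priori bounds for real-analytic circle homeomorphisms with any number of critical points and any irrational rotation number. The proof uses neither real symmetry nor parabolic implosion. It applies to every holomorphic map that acts as an irrational rotation on a quasicircle and has a critical point branching into each side. As a consequence, two analytic multicritical circle maps with the same signature are quasiconformally conjugate near the circle, and they can be joined by an analytic path of such maps.
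\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{On complex bounds}
The renormalizations of a critical circle map are its first return maps to shrinking arcs around a critical point. \emph{Complex a priori bounds} assert that these return maps extend to branched coverings whose domains lie inside their range with a definite modulus. Following Sullivan \cite{S92}, such bounds are the starting point of the complex-analytic theory of renormalization.

For circle maps with one critical point, the bounds were proved by de Faria \cite{dF99} for bounded type rotation numbers. The arithmetic condition was removed by Yampolsky \cite{Y99} in the Epstein class, and by de Faria and de Melo \cite{dFdM00} for all analytic maps. The difficulty in unbounded type is that a return map may be iterated arbitrarily many times near an almost parabolic point.

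For several critical points, a statement of the bounds appears in Yampolsky's note on bi-cubic maps \cite[Theorem 3.2]{Y19}. The subsequent detailed treatment by Estevez, Smania and Yampolsky \cite{ESY} assumes bounded type, as does its application to rigidity in \cite{GY}. Without real symmetry, Lim \cite{L23b} proved complex bounds for invariant quasicircles with one critical point and bounded type rotation number. We remove the restrictions on the rotation number, the number of critical points and the symmetry at the same time.

Let $\Gamma\subset\C$ be a Jordan curve with exterior $\Omega^+$ and interior $\Omega^-$. Suppose that a map $f$, holomorphic near $\Gamma$, restricts to an orientation preserving homeomorphism of $\Gamma$. If $c\in\Gamma$ has local degree $d(c)$, then $f^{-1}(\Gamma)$ cuts a neighborhood of $c$ into $2d(c)$ sectors. We write $2d^\pm(c)-1$ for the number of them in $\Omega^\pm$.

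\begin{definition}\label{def}
We call $f$ a \emph{critical quasicircle map} if
\begin{enumerate}[label=(\Roman*)]
\item $\Gamma$ is a $K$-quasicircle;
\item $f|_\Gamma$ is conjugate to the rotation by an irrational angle $\theta$;
\item some critical point on $\Gamma$ has $d^+\geq2$, and some critical point has $d^-\geq 2$.
\end{enumerate}
Its \emph{total criticality} is $\dd=\sum_{c\in\Gamma}(d(c)-1)$.
\end{definition}

An \emph{analytic multicritical circle map} is an orientation preserving real-analytic homeomorphism of the unit circle $\T$ with irrational rotation number and at least one critical point. By Yoccoz's theorem \cite{Yo84}, it satisfies Definition \ref{def} with $K=1$. The Herman quasicircles constructed in \cite{L23a} give examples without symmetry. Let $p_n/q_n$ be the convergents of $\theta$. The following is our main theorem.

\begin{thmx}[\emph{Complex bounds}]\label{A}
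There is $\mu>0$, depending only on $K$ and $\dd$, with the following property. Let $c\in\Gamma$ be a critical point of a critical quasicircle map $f$. For every sufficiently large $m$, there are Jordan disks $\Delta'\Subset\Delta$ and an open arc $X\subset\Gamma\cap\Delta'$ containing $c$, $f^{q_m}(c)$ and $f^{q_{m+1}}(c)$ such that:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $\Delta$ is a $\mu^{-1}$-quasidisk that meets $\Gamma$ in an arc, and
\[
\modu(\Delta\setminus\overline{\Delta'})\geq\mu,\qquad \diam\Delta\leq\mu^{-1}|f^{q_m}(c)-c|;
\]
\item for $k\in\{q_m,\,q_{m+1},\,q_m+q_{m+1}\}$ and every open arc $I\subset X$, there is a simply connected domain $U\subset\Delta'$ with $U\cap\Gamma=I$ such that
\[
f^k:U\to(\Delta\setminus\Gamma)\cup f^k(I)
\]
is a branched covering.
\end{enumerate}
\end{thmx}

The three iterates in (2) are the three maps of de Faria's holomorphic commuting pair. The constant $\mu$ does not depend on $\theta$, and for circle maps it depends on $\dd$ alone. Our range $\Delta$ is a uniform quasidisk; we do not claim that it can be taken round.

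\subsection{On quasiconformal rigidity}
Two analytic multicritical circle maps have the \emph{same signature} if an orientation preserving conjugacy between them preserves the local degree at every point. Estevez and de Faria \cite[Theorem A]{EdF} proved that a conjugacy between $C^3$ multicritical circle maps is quasisymmetric whenever it matches their critical points. Complex bounds allow us to extend it off the circle.

\begin{thmx}\label{B}
Let $f$ and $g$ be analytic multicritical circle maps, and let $h$ be a conjugacy between them that preserves orientation and local degrees. Then $h$ extends to a quasiconformal conjugacy between $f$ and $g$ on a neighborhood of $\T$.
\end{thmx}

\begin{corx}\label{Cc}
Any two analytic multicritical circle maps with the same signature are joined by a real-analytic path of analytic multicritical circle maps with that signature.
\end{corx}

\subsection{Outline}
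Our strategy has some parallels with Lim's a priori bounds for Herman rings \cite{L23a}, which build on the near-degenerate regime of Kahn, Lyubich and Dudko \cite{K06,KL09,DL22}. There, degeneration is attached to a combinatorial piece of the invariant curve. The rotation spreads it to many disjoint pieces, and it is then played against the limited room in the plane, with preimages of the curve serving as fences. Lim applies this scheme to the shape of the curve. We study the shape of the domains of inverse branches, which we call \emph{cells}.

In Section \ref{s:spread}, we show that the rotation transports bounds between pieces of the same level with bounded loss. The tools there are versions of the almost Schwarz lemma of \cite{dFdM00} and of the real bounds of Herman, \'Swi\k{a}tek and Petersen \cite{Pe04}. We include proofs in order to control the constants.

Section \ref{s:cells} contains the new step. Fences prevent a cell from returning to the curve away from the piece where it is attached. So a cell can only fail to be compactly contained in its range by filling almost all of a wide wave over the curve. Two disjoint cells cannot both do this. Hence some piece at each level carries no degenerate cell.

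In Section \ref{s:bounds}, we route an arbitrarily long orbit through this good piece and prove Theorem \ref{A}. Since a return to the good piece costs nothing, the length of a parabolic passage never enters the estimates. Section \ref{s:rigidity} proves Theorem \ref{B} by Sullivan's pullback argument.

\section{Preliminaries}

Unless otherwise stated, constants depend only on $K$, $\dd$ and the parameters named in the statement. We write $a\lesssim b$ if $a\leq Cb$ for such a constant, and $a\asymp b$ if also $b\lesssim a$. The meaning of ``$n$ sufficiently large'' may depend on $f$.

\subsection{Irrational rotations}
The \emph{combinatorial length} $|I|$ of an arc $I\subset\Gamma$ is its mass for the invariant probability measure. Set $l_n=|q_n\theta-p_n|$, and use the following notation:
\begin{itemize}
\item[$\rhd$] $I_n(x)$ is the arc of length $l_n$ from $x$ to $f^{q_n}(x)$;
\item[$\rhd$] $\sigma_n(x)=\diam I_n(x)$;
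\item[$\rhd$] $T_n(x,L)$ is the open arc of combinatorial length $2Ll_n$ centered at $x$.
\end{itemize}
Thus $f(T_n(x,L))=T_n(f(x),L)$. We use two standard properties of rotations.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Any $q_{n+1}$ consecutive points of an orbit are $l_n$-separated, and they meet every open arc of length $2l_n$.
\item\label{C2} Every orbit enters $I_n(y)$ in fewer than $2q_{n+1}$ steps. Every point of $I_n(y)$ returns to it under $f^{q_{n+1}}$ or $f^{q_{n+1}+q_n}$.
\end{enumerate}

\subsection{Harmonic neighborhoods}
Let $T\subset\Gamma$ be an open arc. For $z\in\Omega^\pm$, let $\omega(z,T)$ be $\pi$ times the harmonic measure of $T$ in $\Omega^\pm$ about $z$. Put $\omega=\pi$ on $T$ and $\omega=0$ on $\Gamma\setminus T$. When $\Omega^\pm$ is mapped conformally onto the upper half plane $\Hp$, this is the angle that $T$ subtends at $z$. Define
\[
D_\alpha(T)=\{z:\omega(z,T)>\alpha\}.
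\]
This set increases with $T$ and decreases with $\alpha$.

We say that a subarc $I$ is \emph{$R$-inside} $T$ if both components of $T\setminus I$ have diameter at least $\diam I/R$. The following facts are elementary for the half plane. They carry over to short arcs of $\Gamma$ because the Riemann maps of $\Omega^\pm$ extend quasiconformally to the sphere \cite{A06}. Here $\alpha\leq\pi/2$.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} $D_\alpha(T)$ is a $C(\alpha)$-quasidisk of diameter at most $C(\alpha)\diam T$, and it meets $\Gamma$ in $T$.
\item\label{Q2} If $z\notin\Gamma$ and $\dist(z,T)\leq R\min\{\diam T,\dist(z,\Gamma\setminus T)\}$, then $\omega(z,T)\geq 1/C(R)$.
\item\label{Q3} If $I$ is $R$-inside $T$, then $D_\alpha(T)$ contains the neighborhood of radius $\diam I/C(R,\alpha)$ of $I\cup D_{2\alpha}(I)$.
\end{enumerate}
For a domain $V$ and an open arc $I\subset V\cap\Gamma$, we write $V^\pm=V\cap\Omega^\pm$ and
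\[
V[I]=(V\setminus\Gamma)\cup I.
\]

\subsection{Pullbacks and cells}
Fix $\delta>0$ with the following property. For every $x\in\Gamma$, the $2\delta$-disk around $f(x)$ is covered by a neighborhood of $x$ on which $f$ is univalent or conformally equivalent to a power map.

Let $V$ be a simply connected domain with $V\cap\Gamma=f^k(I)$. Put $V_k=V$, and let $V_t$ be the component of $f^{-1}(V_{t+1})$ containing $f^t(I)$. We call $V_0$ the \emph{pullback of $V$ along $I$}. It is \emph{well defined} if every $V_t$ has diameter less than $\delta$. In that case each $V_t$ is simply connected, $V_t\cap\Gamma=f^t(I)$, and $f^k:V_0\to V$ is a branched covering with all critical values on $\Gamma$.

The components of $V_0\setminus f^{-k}(\Gamma)$ are called \emph{cells}. Each lies on one side of $\Gamma$.

\begin{lemma}[Fences]\label{tree}
Let $W$ be a well defined pullback of $V=D_\alpha(T)$ under $f^k$.
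\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item The graph $G=W\cap f^{-k}(\Gamma)$ is a tree.
\item Every cell $U$ maps conformally onto $V^+$ or $V^-$. Its boundary in $W$ is an arc $\gamma_U\subset G$ that maps homeomorphically onto $T$.
\item If $k\geq q_{n+1}$, then $\gamma_U$ contains no subarc of $\Gamma$ of length greater than $2l_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (2) holds because $V^\pm$ are Jordan disks free of critical values. Since each cell has a single boundary arc in $W$, the graph $G$ is connected. A cycle in $G$ would bound a disk in $W$ whose image is a bounded open set with boundary in the arc $T$. This is impossible, so (1) holds.

Suppose that $\gamma_U$ contains a subarc of $\Gamma$ longer than $2l_n$. Near each interior point of this subarc, $U$ fills a whole side of $\Gamma$. By \ref{C1} and Definition \ref{def}(III), one of these points lands, in fewer than $q_{n+1}$ steps, on a critical point that branches into this side. At that point an edge of $G$ enters the side, which is a contradiction.
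\end{proof}

\section{Spreading along the curve}\label{s:spread}

\subsection{Pulling back with bounded loss}

\begin{lemma}\label{pull}
For every $L\geq2$ there is $b=b(L)\in(0,1)$ such that the following holds for every $\alpha_0>0$ and all sufficiently large $n$. Let $|T|\leq2Ll_n$, $k\leq Lq_{n+1}$ and $\alpha\in[\alpha_0,\pi/2]$. Then the pullback of $D_\alpha(f^k(T))$ along $T$ is well defined, has degree at most $1/b$, and lies in $D_{b\alpha}(T)$.
\end{lemma}

\begin{proof}
Write $T_t=f^t(T)$. By \ref{C1}, no point lies in more than $C(L)$ of the arcs $T_0,\dots,T_k$. So at most $C(L)\dd$ of them contain a critical point, and this bounds the degree.

Fix Riemann maps $\varphi^\pm$ from $\Omega^\pm$ onto the unit disk. Let $\lambda_t$ be the larger of the lengths of the two arcs $\varphi^\pm(T_t)$. Then $\sum_t\lambda_t\leq4\pi C(L)$ and $\max_t\lambda_t\to0$ as $n\to\infty$. Hence $\sum_t\lambda_t^2\to0$.

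It therefore suffices to prove the following one-step estimate and to induct backward on $t$. Suppose that $s=\lambda_{t+1}/\beta$ is small. Then the pullback of $V=D_\beta(T_{t+1})$ along $T_t$ lies in $D_{\beta'}(T_t)$, where
\[
\beta'=\begin{cases}(1-C_fs^2)\beta&\text{if $T_t$ contains no critical point,}\\ b_0\beta&\text{otherwise.}\end{cases}
\]
Here $C_f$ may depend on $f$, while $b_0$ depends only on $K$ and $\dd$.

Let $B^\pm\subset\Omega^\pm$ correspond under $\varphi^\pm$ to a half disk of small fixed radius centered on $\varphi^\pm(T_{t+1})$. In this coordinate, let $y$ be the distance from $z\in V^\pm$ to the unit circle. The harmonic measures of $T_{t+1}$ about $z$ in $B^\pm$ and in $\Omega^\pm$ differ by at most $C_fy\lambda$, where $\lambda$ is the length of $\varphi^\pm(T_{t+1})$. The second measure is at least a constant times $y\lambda/s^2$. So their ratio is at least $1-C_fs^2$, after enlarging $C_f$.

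Each cell is the image of $V^\pm$ under a branch $\psi$ of $f^{-1}$. This branch extends to $B^\pm$ and takes values on one side of $\Gamma$. Thus $u=\omega(\psi(\cdot),T_t)$ is a positive harmonic function on $B^\pm$. If its boundary values on $T_{t+1}$ are at least $a$, the maximum principle gives
\[
u\geq\frac a\pi(1-C_fs^2)\,\omega(\cdot,T_{t+1})\quad\text{on }V^\pm.
\]
If $T_t$ contains no critical point, we can take $a=\pi$.

Suppose that $T_t$ contains a critical point $c$. The local preimage of $T_{t+1}$ is a star centered at $c$. Its rays are images of the two components of $T_t\setminus\{c\}$ under the local deck transformations, so they have diameter at most $2\diam T_t$. By \ref{Q2}, we obtain a definite $a>0$ once we show that
\[
\dist(z,\Gamma)\gtrsim|z-c|\quad\text{for every point $z\notin\Gamma$ of the star.}
\]
Suppose that $z'\in\Gamma$ and $|z-z'|\leq\varepsilon|z-c|$. Since $\Gamma$ has bounded turning, $f(z)$ and $f(z')$ are joined by an arc of $\Gamma$ of diameter $\lesssim\varepsilon|f(z)-f(c)|$. For small $\varepsilon$, the lift of this arc starting at $z'$ ends at $z$. That lift lies in $\Gamma$, so $z\in\Gamma$, a contradiction.
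\end{proof}

The next lemma is the form in which degeneration spreads: if a piece is conformally close to the complement of a larger piece, then so are its forward images. Compare \cite[\S4.1]{L23a}.

\begin{lemma}\label{spread}
Given $L$ and $R$, there is $R'$ such that the following holds for large $n$. Let $I\subset T$, $|T|\leq2Ll_n$ and $k\leq Lq_{n+1}$. Suppose that $f^k(I)$ is $R$-inside $f^k(T)$. Then the pullback $W$ of $D_{\pi/2}(f^k(T))$ along $T$ contains the neighborhood of $I$ of radius $\diam I/R'$. In particular, $I$ is $R'$-inside $T$.
\end{lemma}

\begin{proof}
By \ref{Q3}, the curves joining $f^k(I)$ to $\partial D_{\pi/2}(f^k(T))$ have bounded extremal width. Passing to a branched covering multiplies width by at most the degree. So, by Lemma \ref{pull}, the curves joining $I$ to $\partial W$ have bounded width too. Both $\overline I$ and $\partial W$ are continua of diameter at least $\diam I$. Hence their distance is $\gtrsim\diam I$. Finally, the endpoints of $T$ lie on $\partial W$.
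\end{proof}

\subsection{Real bounds}

\begin{proposition}\label{real}
For every $L$ and all large $n$, every subarc of $T_n(x,L)$ of length at least $l_n$ has diameter comparable to $\sigma_n(x)$, with a constant depending on $L$.
\end{proposition}

\begin{proof}
Let $x_*$ minimize $\sigma_n$, and put $A_j=I_n(f^{jq_n}(x_*))$. Then $A_0$ is $1$-inside $A_{-1}\cup A_0\cup A_1$. Lemma \ref{spread}, applied to $f^{jq_n}$, gives $\diam A_{-j}\lesssim\diam A_{-j+1}$ for $j=1,2,3$. So these arcs have diameter $\asymp\sigma_n(x_*)$.

Given $x$, use \ref{C1} to find $k<q_{n+1}$ with $f^k(I_n(x))\subset A_{-3}\cup A_{-2}\cup A_{-1}$. The two arcs of length $l_n$ adjacent to $f^k(I_n(x))$ have diameter at least $\sigma_n(x_*)$. By Lemma \ref{spread}, $\sigma_n(x)\lesssim\sigma_n(f^{\pm q_n}(x))$. As $x$ is arbitrary, adjacent arcs of length $l_n$ have comparable diameters. The proposition follows, since an arc of length $l_n$ is covered by any arc of that length which meets it, together with its two neighbors.
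\end{proof}

Applying Lemma \ref{spread} to $T_n(x,L)\subset T_n(x,L+1)$ gives the following.

\begin{corollary}\label{normal}
For every $L$ there is $C$ such that, for large $n$ and $k\leq Lq_{n+1}$, the map $f^k$ is holomorphic on the $\sigma_n(x)/C$-neighborhood of $T_n(x,L)$. It sends this neighborhood into the disk of radius $C\sigma_n(f^k(x))$ around $f^k(x)$.
\end{corollary}

\begin{lemma}\label{crit}
For large $n$, if $p\in\Gamma$ is a critical point of $f^{q_{n+1}}$, then $\sigma_{n+1}(p)\asymp\sigma_n(p)$.
\end{lemma}

\begin{proof}
The upper bound follows from Proposition \ref{real}. Put $F=f^{q_{n+1}}$ and $\sigma=\sigma_n(p)$. By Corollary \ref{normal} and the Schwarz lemma,
\[
|F(z)-F(p)|\lesssim|z-p|^2/\sigma\quad\text{for }|z-p|<\sigma/C.
\]
If $|F(p)-p|\leq\varepsilon\sigma$ with $\varepsilon$ small, then $F$ maps the disk of radius $2\varepsilon\sigma$ around $p$ compactly into itself. The orbit of $p$ then converges to a periodic point on $\Gamma$, which is impossible.
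\end{proof}

\section{Degenerate cells}\label{s:cells}

In this section we find, at every deep level, a piece at which pulling back improves the angle by any prescribed factor.

\begin{proposition}[A good piece]\label{good}
Given $L\geq10$, $M\geq1$ and $\alpha^*\in(0,\pi/2M]$, there is $\alpha_*>0$ with the following property. For every large $n$, there are $y\in\Gamma$ and $\alpha\in[\alpha_*,\alpha^*]$ such that, with $A=T_n(y,2)$ and for both $k\in\{q_{n+1},\,q_{n+1}+q_n\}$,
\begin{center}
the pullback of $D_\alpha(T_n(y,L))[f^k(A)]$ along $A$ lies in $D_{M\alpha}(T_n(y,6))$.
\end{center}
\end{proposition}

These pullbacks are well defined by Lemma \ref{pull}. The proof occupies the rest of the section.

\subsection{Passing to a limit}
Suppose that the proposition fails. Then for every $i$ there are a map $f_i$, with the given bounds $K$ and $\dd$, and arbitrarily large levels $n$ at which no $y$ and no $\alpha\in[1/i,\alpha^*]$ work. Choose such a level $n=n_i$ so large that Section \ref{s:spread} applies to $f_i$ for all lengths up to $i+1$ and all angles at least $1/i$. We will pass to subsequences without comment.

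Let $x_*$ minimize $\sigma_n$. Make an affine change of coordinates so that $x_*=0$ and $\sigma_n(x_*)=1$, and denote the resulting curve by $\Gamma_i$. Let $\varphi_i^\pm:\Omega_i^\pm\to\Hp$ be the conformal maps that send $0$ to $0$, send $f_i^{q_n}(0)$ to $1$ or $-1$, and send a point of $\Gamma_i$ farthest from $0$ to $\infty$. Their uniformly quasiconformal extensions converge to maps $\varphi^\pm$ fixing $\infty$. The curves $\Gamma_i$ converge to a quasiline $\Gamma_\infty$.

By Proposition \ref{real}, for every integer $j$ the point at signed combinatorial distance $jl_n$ from $x_*$ converges. The limits tend to $\infty$ as $|j|\to\infty$, because every arc of length $l_n$ has diameter at least $1$ and the curves have uniformly bounded turning. This is the reason for choosing the shortest arc: the combinatorial neighborhoods of $x_*$ exhaust $\Gamma_\infty$, whatever the rotation numbers are. We write $T_\infty(\cdot,\cdot)$ for limits of the arcs $T_n(\cdot,\cdot)$.

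Fix one of the two choices of $k$, and put $F_i=f_i^k$. By Corollary \ref{normal}, $F_i$ converges near $\Gamma_\infty$ to a holomorphic map $F$. It is nonconstant, because $F_i$ moves points by combinatorial distance less than $l_n$.

Let $V_i=D_{1/i}(T_n(x_*,i))$. Let $W_i$ be its pullback under $F_i$, and let $G_i=W_i\cap F_i^{-1}(\Gamma_i)$ be the tree of Lemma \ref{tree}. We consider five candidates for $y$, at combinatorial distances $0,10l_n,\dots,40l_n$ from $x_*$ in one direction.

For each candidate, put $A=T_n(y,2)$, and let $\Sigma_y$ be the component of $G_i\cap F_i^{-1}(F_i(A))$ containing $A$. A cell $U$ of $W_i$ \emph{belongs to $y$} if $\gamma_U$ meets $\Sigma_y$. The pullback of $V_i[F_i(A)]$ along $A$ consists of $\Sigma_y$ and the cells belonging to $y$. Their number is bounded, by Lemma \ref{pull} applied to $A$.

\begin{lemma}\label{fence}
\begin{enumerate}[label=\textnormal{(\arabic*)}]
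\item No cell belongs to two candidates.
\item Every $z\in\Gamma_\infty\setminus T_\infty(y,5)$ has a neighborhood that, for large $i$, meets no cell belonging to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $U$ belongs to $y$ and $y'$. The arc $\gamma_U$ joins the disjoint subtrees $\Sigma_y$ and $\Sigma_{y'}$. It therefore contains the unique path between them in $G_i$. This path is an arc of $\Gamma_i$ of length at least $6l_n$, contradicting Lemma \ref{tree}(3).

For (2), choose $z_i\in\Gamma_i$ converging to $z$. Let $S_i$ be an arc of small fixed diameter having $F_i(z_i)$ well inside it. Put $B_i=D_{\pi/2}(S_i)$, and let $O_i$ be the pullback of $B_i$ containing $z_i$. Since $F_i\to F$ and $F$ is nonconstant, $O_i$ is small and contains a fixed neighborhood of $z$. If the $S_i$ are short enough, then $O_i\cap\Gamma_i$ misses $\overline{T_n(y,4)}$, and $O_i$ is disjoint from $\Sigma_y$. By Lemma \ref{tree}(1), $G_i\cap O_i$ is connected.

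Suppose that a cell $U$ belonging to $y$ meets $O_i$. The set $U\cap F_i^{-1}(B_i)$ is a conformal copy of $B_i^+$ or $B_i^-$, so it lies in $O_i$. Hence $\gamma_U$ meets $G_i\cap O_i$. It then contains the path in $G_i$ from $\Sigma_y$ to $G_i\cap O_i$. This path is the arc of $\Gamma_i$ between $A$ and $O_i$, which is longer than $2l_n$. Again this contradicts Lemma \ref{tree}(3).
\end{proof}

\subsection{At most one wave}
Let a cell lie in $\Omega_i^s$ and map onto $V_i^{s'}$, where $s,s'\in\{+,-\}$. Write its inverse branch in half plane coordinates:
\[
\psi_i=\varphi_i^s\circ F_i^{-1}\circ(\varphi_i^{s'})^{-1}.
\]
The domains of these maps exhaust $\Hp$, their values lie in $\Hp$, and they are locally bounded by Lemma \ref{pull}. We may assume that the branches of all cells belonging to the five candidates converge, for both values of $k$. Each limit $\psi$ is either a constant in $\overline\Hp$ or a univalent self-map of $\Hp$.

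Every holomorphic self-map of $\Hp$ has a nontangential limit $\kappa=\lim_{z\to\infty}\psi(z)/z\in[0,\infty)$. We call the limit cell \emph{degenerate} if $\kappa>0$. Its image then contains every sufficiently large half annulus, apart from two thin sectors along $\R$. In the language of \cite[\S3]{L23a}, it fills almost all of an arbitrarily wide wave.

In particular, a degenerate cell contains all sufficiently high points of the imaginary axis. For fixed $k$ and $s$, distinct cells are disjoint, and by Hurwitz's theorem so are the images of their nonconstant limits. Hence there is at most one degenerate cell for each pair $(k,s)$, and at most four in total. By Lemma \ref{fence}(1), \emph{one of the five candidates has no degenerate cell}. We fix this candidate $y$.

\subsection{Nondegenerate cells contract}
Consider a cell belonging to $y$, with limit $\psi$. Put $(a,b)=\varphi^s(T_\infty(y,6))$. Let $u_i(z)$ be the angle subtended by $\varphi_i^s(T_n(y,6))$ at $\psi_i(z)$.

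If $\psi$ is constant, Lemma \ref{fence}(2) shows that its value lies in $\Hp\cup(a,b)$. So in all cases $u_i$ converges locally uniformly to a bounded positive harmonic function $u$ on $\Hp$.

\begin{lemma}\label{sublinear}
We have $u(z)\,|z|^2/\im z\to\infty$ as $z\to\infty$ in $\Hp$.
\end{lemma}

\begin{proof}
This is clear if $\psi$ is constant. Otherwise,
\[
u=\im\log\frac{\psi-b}{\psi-a},\qquad u(z)=\frac1\pi\int_\R\frac{u(x)\im z}{|z-x|^2}\,dx .
\]
If $\int_\R u=\infty$, the assertion follows by restricting the Poisson integral to larger and larger bounded intervals.

Suppose that $\int_\R u=\pi\nu<\infty$. Then, for some real $\beta$,
\[
\log\frac{\psi(z)-b}{\psi(z)-a}=\beta+\frac1\pi\int_\R\frac{u(x)\,dx}{x-z}.
\]
At $z=\mathrm it$, the right side equals $\beta+\mathrm i\nu/t+o(1/t)$ as $t\to\infty$. If $\beta\neq0$, then $\psi(\mathrm it)$ converges to a point of $\R\setminus[a,b]$. This contradicts Lemma \ref{fence}(2). If $\beta=0$, then $\psi(\mathrm it)/\mathrm it\to(b-a)/\nu>0$, so the cell is degenerate. This contradicts the choice of $y$.
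\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
Let $v(z)$ be the angle subtended by $\varphi^{s'}(T_\infty(y,L))$ at $z$. For large $|z|$, it is at most a constant times $\im z/|z|^2$. By Lemma \ref{sublinear}, there is $R$ such that $u\geq3Mv$ whenever $|z|\geq R$. We take $R$ larger than twice the modulus of each endpoint of that interval.

For large $i$, the half disk $\{z\in\Hp:|z|\leq R\}$ corresponds to a subset of $D_{\pi/2}(T_n(x_*,L'))$, for some fixed $L'$. By Lemma \ref{pull}, its image in the cell stays in a bounded set. By Lemma \ref{fence}(2) and compactness, this image stays a definite distance away from $\Gamma_i\setminus T_n(y,6)$. So \ref{Q2} gives $\alpha_1>0$ such that $u_i\geq\alpha_1$ on the half disk for all large $i$.

There are only finitely many cells, so we may use the same $R$ and $\alpha_1$ for all of them. Fix $\alpha<\min\{\alpha^*,\alpha_1/2M\}$. In half plane coordinates, the part of $D_\alpha(T_n(y,L))^{s'}$ outside the half disk lies in a fixed compact subset of $\Hp$. On that set the convergence is uniform, so $u_i\geq2M\alpha$ there for large $i$. On the half disk, $u_i\geq\alpha_1>2M\alpha$.

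Thus $\omega(\cdot,T_n(y,6))\geq2M\alpha$ on every cell of the pullback in the proposition. The pullback consists of these cells, of $A$, and of arcs off $\Gamma_i$ in their closures. So it lies in $D_{M\alpha}(T_n(y,6))$. As $\alpha\geq1/i$ for large $i$, this contradicts the choice of $n_i$.
\end{proof}

\section{A priori bounds}\label{s:bounds}

We now spread the estimate from the good piece to every piece. The resulting bound holds for arbitrarily long orbits.

\begin{theorem}[Backward stability]\label{stable}
Given $L\geq10$ and $M\geq1$, there is $\alpha_*>0$ with the following property. For every large $n$, there is $\alpha\in[\alpha_*,\pi/2M]$ such that, for all $x\in\Gamma$, all open arcs $I\subset T_n(x,1)$ and all $k\geq6q_{n+1}$,
\begin{center}
the pullback of $D_\alpha(T_n(f^k(x),L))[f^k(I)]$ along $I$\\
is well defined and lies in $D_{M\alpha}(T_n(x,7))$.
\end{center}
\end{theorem}

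\begin{proof}
Let $b=b(L+1)$ be the constant of Lemma \ref{pull}. Apply Proposition \ref{good} with $L+1$, with $M'=M/b^2$, and with $\alpha^*=\pi/2M'$. We obtain a point $y$ and an angle $\alpha'$. Set $\alpha=\alpha'/b$.

Write $x_t=f^t(x)$. By \ref{C2}, there are times $t_0<t_1<\dots<t_r\leq k$, with $r\geq1$, such that
\begin{itemize}
\item[$\rhd$] $x_{t_j}\in I_n(y)$ for every $j$;
\item[$\rhd$] $t_0<2q_{n+1}$ and $k-t_r<2q_{n+1}$;
\item[$\rhd$] $t_{j+1}-t_j\in\{q_{n+1},\,q_{n+1}+q_n\}$.
\end{itemize}
In particular, $f^{t_j}(I)\subset T_n(y,2)$ for every $j$. Let $V_t$ be the pullback at time $t$. Recall that $V_t\cap\Gamma=f^t(I)$.

By Lemma \ref{pull},
\[
V_{t_r}\subset D_{b\alpha}(T_n(x_{t_r},L))\subset D_{\alpha'}(T_n(y,L+1)).
\]
Suppose that $V_{t_{j+1}}$ lies in $D_{\alpha'}(T_n(y,L+1))$. Then Proposition \ref{good} gives
\[
V_{t_j}\subset D_{M'\alpha'}(T_n(y,6))\subset D_{\alpha'}(T_n(y,L+1)).
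\]
By induction, $V_{t_0}\subset D_{M'\alpha'}(T_n(x_{t_0},7))$, however large $r$ is. One more application of Lemma \ref{pull} gives $V_0\subset D_{bM'\alpha'}(T_n(x,7))$, and $bM'\alpha'=M\alpha$.

Between consecutive times, Lemma \ref{pull} keeps all the domains $V_t$ small. So the pullback is well defined.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $n=m-7$. Since $q_{j+2}\geq2q_j$, we have $q_m\geq8q_{n+1}$. Apply Theorem \ref{stable} with $L=10$ and $M=2$, and set
\[
X=T_n(c,1),\qquad\Delta'=D_{2\alpha}(T_n(c,7)),\qquad\Delta=D_\alpha(T_n(c,9)).
\]
For each of the three values of $k$, we have $f^k(c)\in X$. Hence $\Delta\subset D_\alpha(T_n(f^k(c),10))$, and (2) follows from Theorem \ref{stable} with $x=c$.

The angle $\alpha$ is bounded below in terms of $K$ and $\dd$. By Proposition \ref{real}, \ref{Q1} and \ref{Q3}, $\Delta$ is a uniform quasidisk, $\modu(\Delta\setminus\overline{\Delta'})\gtrsim1$, and $\diam\Delta\lesssim\sigma_n(c)$. Seven applications of Lemma \ref{crit} give $\sigma_n(c)\asymp\sigma_m(c)$. Finally, $\sigma_m(c)\asymp|f^{q_m}(c)-c|$ by bounded turning.
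\end{proof}

\section{Quasiconformal rigidity}\label{s:rigidity}

In this section $\Gamma=\T$, and $f$, $g$, $h$ are as in Theorem \ref{B}. By \cite[Theorem A]{EdF}, $h$ is quasisymmetric. A tilde marks the object for $g$ that corresponds to an object for $f$, and \emph{symmetric} refers to reflection in $\T$. Constants may now depend on $f$ and $g$.

\subsection{The initial map}
We need a standard interpolation lemma.

\begin{lemma}\label{glue}
Let $D=D_\alpha(T)$ and $\tilde D=D_{\tilde\alpha}(h(T))$ be small.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item There is a symmetric quasiconformal extension $H_0$ of $h$ with $H_0(D)=\tilde D$.
\item Let $E\subset D$ be a symmetric full continuum. Let $\Phi$ be a symmetric quasiconformal embedding of a neighborhood of $E$, equal to $h$ on $\T$, with $\Phi(E)\subset\tilde D$. Then some symmetric quasiconformal extension of $h$ equals $\Phi$ on $E$ and equals $H_0$ outside $D$.
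\end{enumerate}
\end{lemma}

\begin{proof}
Use M\"obius coordinates in which one side of $\T$ is $\Hp$, and $T$ and $h(T)$ are both $(0,\infty)$. Then $D\cap\Hp$ and $\tilde D\cap\Hp$ are sectors. Map the point of modulus $r$ on the boundary ray of the first sector to the point of modulus $h(r)$ on that of the second. On each of the two sectors of $\Hp$, the boundary map becomes quasisymmetric after opening the sector by a power map. So it extends quasiconformally, and reflection gives (1).

For (2), choose a symmetric analytic Jordan neighborhood $O$ of $E$ with $\overline O\subset D$ and $\Phi(\overline O)\subset\tilde D$. The parts of $D\setminus\overline O$ and $\tilde D\setminus\Phi(\overline O)$ on one side of $\T$ are quasidisks. The maps $\Phi$, $h$ and $H_0$ define a homeomorphism between their boundaries, which is locally the restriction of a quasiconformal map. It therefore extends quasiconformally \cite[Chapter II]{LV}. Reflect once more.
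\end{proof}

Fix a critical point $c$ and a large $m$. Take $X$, $\Delta'$, $\Delta$ from the proof of Theorem \ref{A}, and likewise for $g$ at $h(c)$. Let $H_0$ be given by Lemma \ref{glue}(1), with $H_0(\Delta)=\tilde\Delta$. Put
\[
\xi=f^{q_m},\qquad\eta=f^{q_{m+1}}.
\]
Let $X_+$ and $X_-$ be the components of $X\setminus\{c\}$ containing $\xi(c)$ and $\eta(c)$ respectively. For $\zeta\in\{\xi,\eta\}$, let $W_\zeta\subset\Delta'$ be the pullback of $\Delta[\zeta(X)]$ along $X$.

Near $c$, the set $f^{-1}(\T)$ cuts the plane into $2d(c)\geq6$ sectors. Let $S$ be the union of the two sectors adjacent to $X_+$. Each cell of $W_\xi$ or $W_\eta$ lies in a single sector. We call \emph{petals} the cells of $W_\eta$ inside $S$ and the cells of $W_\xi$ outside $S$.

The petals are finitely many and pairwise disjoint. Define $F=\eta$ on those inside $S$ and $F=\xi$ on the others. Then $F$ maps each petal conformally onto $\Delta^+$ or $\Delta^-$. Let $Y\subset\overline{\Delta'}$ be the closure of the union of the petals; it contains a neighborhood of $X$. It is connected, because the part of $W_\zeta$ in a closed sector contains $c$ and is a homeomorphic lift of one half of $f(W_\zeta)$.

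\begin{lemma}\label{initial}
There is a symmetric quasiconformal extension $H_1$ of $h$, equal to $H_0$ outside $\Delta$, that maps petals onto petals and satisfies $\tilde F\circ H_1=H_0\circ F$ on them.
\end{lemma}

\begin{proof}
Fix $\zeta$, and lift $H_0$ one step at a time along the pullback defining $W_\zeta$. At each step, work on a small symmetric Jordan neighborhood of the filled closure of the current domain. Over it, $f$ and $g$ are either both univalent, or both power maps of the same degree whose critical values are matched by $h$. So a symmetric quasiconformal lift equal to $h$ on $\T$ exists.

Stop one step before the end. We obtain a map defined near the filled closure of $f(W_\zeta)$. By Lemma \ref{glue}(2), it extends to a quasiconformal extension $\Psi_\zeta$ of $h$. We may arrange that $\Psi_\xi$ and $\Psi_\eta$ both map a small harmonic neighborhood containing $f(\overline\Delta)$ onto the same small harmonic neighborhood of $g(h(c))$.

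Define $\Phi$ near $\overline\Delta$ by lifting $\Psi_\eta$ on $S$ and $\Psi_\xi$ on the other sectors. Both maps equal $h$ on $\T$, so the lifts agree on the rays between sectors. Thus $\Phi$ is a symmetric quasiconformal embedding, equal to $h$ on $\T$. It maps petals onto petals, and $\tilde F\circ\Phi=H_0\circ F$ on them. Since $\Phi(Y)=\tilde Y\subset\tilde\Delta$, we can apply Lemma \ref{glue}(2) to the filling of $Y$.
\end{proof}

\subsection{The pullback argument}

\begin{lemma}\label{dense}
The set of points whose $F$-orbit stays in the petals forever has empty interior.
\end{lemma}

\begin{proof}
Suppose that it contains a disk with center $z_0$, and put $z_j=F^j(z_0)$. By the Schwarz lemma, the derivative of $F^j$ at $z_0$ is bounded in the hyperbolic metric of $\Delta^+\cup\Delta^-$.

Let $U_r(z_j)$ be the component of the domain of $F^r$ containing $z_j$. It maps conformally onto $\Delta^+$ or $\Delta^-$. So the hyperbolic derivative of $F^r$ at $z_j$ is at least $1$. It is at least $1+\varepsilon(C)$ if $U_r(z_j)$ omits a point within hyperbolic distance $C$ of $z_j$. To reach a contradiction, it suffices to find such omitted points for infinitely many $j$, with a fixed $C$.

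If $z_j$ does not approach $\T$, it returns infinitely often to a compact subset of $\Delta\setminus\T$. We can then use a fixed point outside $Y$ on each side. So assume that $\dist(z_j,\T)\to0$.

Let $x(z)$ be the point of $\T$ nearest to $z$, and put
\[
y_n(z)=\dist(z,\T)/\sigma_n(x(z)).
\]
Fix a large constant $\Lambda$. Call $z$ \emph{exposed} if $\Lambda^{-1}\leq y_n(z)\leq\Lambda$ for some $n$.

\smallskip\noindent\textbf{Claim 1.} \emph{An exposed point $z_j$ close to $\T$ has an omitted point within bounded hyperbolic distance.}

Let $n$ be a level at which $z_j$ is exposed; it is large. By Corollary \ref{normal}, the maps $f^{q_{n+1}}$, rescaled by $\sigma_n(x)$ near $T_n(x,2)$, form a precompact family with nonconstant limits. By \ref{C1}, every limit has a critical point on the limiting line. Hence the preimage of that line under the limit map contains points off the line, on both sides. This property persists under approximation.

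So there is a point $w$, on the same side as $z_j$, with
\[
\dist(w,\T)\asymp\sigma_n(x(z_j)),\qquad|w-z_j|\lesssim\sigma_n(x(z_j)),\qquad f^{q_{n+1}}(w)\in\T .
\]
Since $z_j\in Y\Subset\Delta$, the hyperbolic distance from $w$ to $z_j$ is bounded. For $r\geq q_{n+1}$, the domain $U_r(z_j)$ omits $w$, because $F^r$ maps it off $\T$.

\smallskip\noindent\textbf{Claim 2.} \emph{Infinitely many $z_j$ are exposed.}

Let $P$ be the finite set of critical points of $\xi$ and $\eta$ on $\T$, and fix a small $\varepsilon>0$. Suppose that $z$ is close to $\T$ and that $\dist(z,\T)\geq\varepsilon|z-p|$ for some $p\in P$. By Lemma \ref{crit}, there is $n$ with $x(z)\in T_n(p,1)$ and $\sigma_n(p)\asymp|z-p|$. By Proposition \ref{real}, $z$ is exposed, provided $\Lambda$ is large.

Now let $z$ be a point of a petal, close to $\T$ and not exposed. Put $x=x(z)$ and $\rho=\dist(z,\T)$. By the previous paragraph, the branch $\zeta$ of $F$ at $z$ is nearly affine on the disk of radius $2\rho$ around $x$. Hence
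\[
\dist(F(z),\T)\asymp|\zeta'(x)|\rho,\qquad|x(F(z))-\zeta(x)|\lesssim|\zeta'(x)|\rho .
\]
If $y_n(z)>\Lambda$, then also $\sigma_n(\zeta(x))\lesssim|\zeta'(x)|\rho$. For large $n$, Proposition \ref{real} gives $\sigma_n(x')\lesssim\sigma_n(x'')+|x'-x''|$ for all $x',x''\in\T$. It follows that $y_n(F(z))\geq1/C$, where $C$ does not depend on $\Lambda$. Take $\Lambda>C$. If $F(z)$ is not exposed either, then $y_n(F(z))>\Lambda$.

Suppose that no $z_j$ with $j\geq j_0$ is exposed, where $j_0$ is large. Choose a large $n$ with $y_n(z_{j_0})>\Lambda$. Then $y_n(z_j)>\Lambda$ for all $j\geq j_0$. Since $\sigma_n$ has a positive minimum, this contradicts $\dist(z_j,\T)\to0$.

\smallskip
The two claims give the required omitted points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Define $H_{j+1}$ to be $H_1$ outside the petals, and
\[
H_{j+1}=(\tilde F|_{\tilde U})^{-1}\circ H_j\circ F\quad\text{on each petal }U.
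\]
Inductively, every $H_j$ equals $H_0$ on $\T\cup\partial\Delta$. So $H_{j+1}$ agrees with $H_1$ on the boundaries of the petals, which are piecewise analytic. It is therefore quasiconformal, with dilatation at most that of $H_1$.

The sequence $H_j(z)$ is eventually constant if the orbit of $z$ leaves the petals. By Lemma \ref{dense} and equicontinuity, $H_j$ converges to a quasiconformal extension $H$ of $h$. It satisfies $H\circ F=\tilde F\circ H$ on the petals.

Thus $H$ conjugates $\eta$ to $\tilde\eta$ near $X_+$, and $\xi$ to $\tilde\xi$ near $X_-$. In each sector at $c$, one of these two relations holds. Since $\eta(c)\in X_-$ and $\xi(c)\in X_+$, the map $H$ conjugates $\xi\circ\eta=\eta\circ\xi$ to $\tilde\xi\circ\tilde\eta$ on a full neighborhood of $c$. On this neighborhood,
\[
\tilde\xi\circ(H\circ\eta)=H\circ\xi\circ\eta=\tilde\xi\circ(\tilde\eta\circ H).
\]
The maps $H\circ\eta$ and $\tilde\eta\circ H$ agree on $\T$. By uniqueness of lifts on a punctured neighborhood of $c$, they agree near $c$. The same argument applies to $\xi$. So $H$ conjugates both $\xi$ and $\eta$ near $c$.

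Let $J=I_m(c)\cup I_{m+1}(c)$. For $x\in\T$, choose $k\geq0$ such that $f^k(x)$ lies in the interior of $J$. Let $H_x$ be the germ at $x$ that equals $h$ on $\T$ and satisfies
\[
g^k\circ H_x=H\circ f^k .
\]
It exists and is unique because $h$ preserves local degrees.

The passage from one visit to the interior of $J$ to the next is a composition of $\eta$ on $I_m(c)$ and $\xi$ on $I_{m+1}(c)$. The map $H$ conjugates each of these near the closed arc in question. Hence $H_x$ does not depend on $k$. The germs therefore define a single locally quasiconformal map near $\T$, with the dilatation bound of $H$. This map is injective on $\T$, and so on a neighborhood of $\T$. By construction it conjugates $f$ to $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cc}]
Restrict the conjugacy of Theorem \ref{B} to a smaller annulus, and extend it to a symmetric quasiconformal map $H$ of the sphere fixing $0$ and $\infty$. Its Beltrami coefficient $\nu$ is $f$-invariant near $\T$. Write $H(1)=e^{\mathrm ia}$.

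For $t\in[0,1]$, let $H^t$ be the quasiconformal map with coefficient $t\nu$ that fixes $0$ and $\infty$ and sends $1$ to $e^{\mathrm ita}$. It is symmetric, and $f_t=H^t\circ f\circ(H^t)^{-1}$ is holomorphic near $\T$. So $f_t$ is an analytic multicritical circle map with the signature of $f$. By the Ahlfors--Bers theorem, it depends real-analytically on $t$. Finally, $f_0=f$ and $f_1=g$.
\end{proof}

\end{document}
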